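\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\uM}{\underline{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[The multiparameter polynomial ergodic theorem]{Convergence in the multiparameter polynomial ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2023, Bourgain, Mirek, Stein, and Wright proved that ergodic averages along an integer polynomial in two variables converge almost everywhere when the ranges of the two variables grow independently. They conjectured that the same holds for any number of variables, polynomials, and commuting transformations. We prove this conjecture, for all functions in $L^p$ with $1<p<\infty$. We also show that any of the variables can be restricted to the primes, and that integer parts of real polynomials can be allowed.
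\end{abstract}
\maketitle

\section{Introduction}
Let $T_1,\ldots,T_k$ be commuting invertible measure preserving transformations of a $\sigma$-finite space $(X,\mathcal{X},\mu)$. By the ergodic theorem of Dunford~\cite{D} and Zygmund~\cite{Z}, if $f\in L^p(\mu)$ and $1<p<\infty$, then the averages
$$
\frac{1}{M_1\cdots M_k}\sum_{n_1=1}^{M_1}\cdots\sum_{n_k=1}^{M_k} f(T_1^{n_1}\cdots T_k^{n_k}x)
$$
converge a.e. as $\uM=\min_i M_i\to\infty$. The point is that no relation is imposed on the sides of the box. Bourgain~\cite{B} extended Birkhoff's theorem in another direction, by replacing the iterate $n$ with an integer polynomial in $n$.

One would like a theorem that contains both results. Let $T_1,\ldots,T_\ell$ be as above and let $P_1,\ldots,P_\ell\in\Z[n_1,\ldots,n_k]$. Let each of $\bS_1,\ldots,\bS_k$ be either $\N$ or the set of primes. For $M\in[2,\infty)^k$ we set
\begin{equation}\label{E:av}
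A_Mf(x)=\E_{n\in \prod_i(\bS_i\cap[1,M_i])}\ f(T_1^{P_1(n)}\cdots T_\ell^{P_\ell(n)}x),
\end{equation}
where $\E$ denotes the average over a finite set. Convergence is well understood in two cases:

$(i)$ The sides are equal. See \cite{MT}, \cite{MST}, and, for prime variables, \cite{T}.

$(ii)$ The variables range over $\N$ and each polynomial depends on only one of them, so that $A_M$ is a product of one-parameter averages. See \cite{MSW}.

When the sides are independent and the variables interact, the main known result is:
\begin{theorem}[{\bf Bourgain, Mirek, Stein, Wright~\cite{BMSW}}]\label{T:BMSW}
Let $k=2$, $\ell=1$, and $\bS_1=\bS_2=\N$. If $1<p<\infty$ and $f\in L^p(\mu)$, then the averages \eqref{E:av} converge a.e. as $\uM\to\infty$.
\end{theorem}
It was conjectured in \cite{BMSW} that for bounded functions on a probability space, and variables ranging over $\N$, convergence holds for all $k$ and $\ell$. This is the multiparameter version of a problem of Bellow and Furstenberg. Averages for flows with continuous time are treated in \cite{KLMP}. The problem is discussed further in \cite{KS}, where related exponential sums are studied, and \cite{M} is a recent survey of the area. We know of no earlier proof of the conjecture, nor of a version of Theorem~\ref{T:BMSW} for the primes. Our main result supplies both:

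\begin{theorem}\label{T:main}
Let $k,\ell\in\N$, $1<p<\infty$, and $f\in L^p(\mu)$. Then the averages \eqref{E:av} have the following properties:

(i) $\norm{\sup_M|A_Mf|}_{p}\leq C\norm{f}_{p}$, where $C$ depends only on $p$, $k$, and the largest degree of the polynomials.

(ii) They converge a.e. and in $L^p(\mu)$ as $\uM\to\infty$.
\end{theorem}
The result is false for $p=1$, already for averages along the squares~\cite{BM}. In the case covered by Theorem~\ref{T:BMSW} an oscillation inequality is also proved in \cite{BMSW}. We neither use nor prove one.

Our second result removes the assumption that the coefficients are integers:
\begin{theorem}\label{T:real}
Theorem~\ref{T:main} remains true, with $C$ depending also on $\ell$, if $P_1,\ldots,P_\ell$ have real coefficients and the iterates $P_j(n)$ are replaced by their integer parts.
\end{theorem}

Parts of the proof resemble the uniformization argument that Frantzikinakis used for the polynomial Wiener-Wintner theorem \cite[Lemma~2.2 and Proposition~2.3]{F}. There one has to control a supremum over polynomial phases. A long average is cut into short blocks. On a block, all leading coefficients in a small neighborhood can be exchanged for its center, so finitely many centers suffice. The lower order terms change from block to block, but the induction hypothesis is uniform in them. Our supremum is over boxes, and two similar devices appear. Passing to blocks lets us read the arithmetic of all long boxes from one short box (Proposition~\ref{P:major}), and lets us replace the shortest variable by a finite list of values (third step of Proposition~\ref{P:key}). We argue by induction on the number of variables. Freezing a variable changes the transformations, but the induction hypothesis is uniform in them.

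Several ingredients are borrowed. The circle method, and the separate treatment of small and large scales in Lemma~\ref{L:key}, go back to Bourgain~\cite{B}. We follow \cite{MT} and \cite{MST} in passing to monomials, in using binary decompositions, and in producing Gauss sums from a short average. Shifted bump functions are handled as in \cite{KMT}. The splitting of coordinates in Proposition~\ref{P:major} is in the spirit of \cite{RS}, and the variables are treated one at a time also in \cite{BMSW}. The main new points are that Lemma~\ref{L:key} applies to an arbitrary family of operators, and the treatment of the frozen variable in Proposition~\ref{P:key}.

Section~2 contains the proof of Theorem~\ref{T:main}. In Section~3 we deduce Theorem~\ref{T:real} from it.

\section{Proof of the multiparameter ergodic theorem}

Let $d\geq1$ bound the degrees of the polynomials, let $\Gamma=\{0,\ldots,d\}^k\setminus\{0\}$, and write $n^\gamma=\prod_in_i^{\gamma_i}$ and $e(t)=e^{2\pi it}$. We fix $\rho\in(1,2]$ and set $\D=\{\rho^j\colon j\in\N\}\cap[2,\infty)$. Implied constants, and the meaning of ``large'', may depend on $k,d,p,\rho$ and on the exponents $\alpha,\beta,\e$, but on nothing else.

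By a \emph{system} we mean a $\sigma$-finite space with commuting invertible measure preserving transformations $T_\gamma$, $\gamma\in\Gamma$. A \emph{symbol} is a smooth function $b(\xi)=\sum_hc_he(h\cdot\xi)$ on $\T^\Gamma$. It acts by
$$
b(T)f=\sum_{h\in\Z^\Gamma}c_h\, f\circ\prod_\gamma T_\gamma^{h_\gamma}.
$$
The map $b\mapsto b(T)$ is multiplicative. On $L^2$ it extends to bounded Borel functions, and $\norm{b(T)f}_2^2=\int|b|^2\,d\sigma_f$, where $\sigma_f$ is the spectral measure of $f$. For a countable family $\cB$ of symbols we define
$$
\cN_p(\cB)=\sup\Big\|\sup_{b\in\cB}|b(T)f|\Big\|_p,
$$
the outer supremum being over all systems and all $f$ with $\norm{f}_p\leq1$. This quantity obeys the triangle inequality and interpolates in $p$. Since all systems are allowed, it does not increase if we compose the symbols with a fixed homomorphism of tori or multiply them by a fixed character. Also,
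\begin{equation}\label{E:square}
\cN_2(\cB)^2\leq\sup_\xi\sum_{b\in\cB}|b(\xi)|^2.
\end{equation}

Let $\nu_{i,N}$ be the probability measure on $\bS_i\cap[1,N]$ that is uniform if $\bS_i=\N$, and otherwise gives the prime $n$ a mass proportional to $\log n$. We set $\nu_M=\prod_i\nu_{i,M_i}$ and
$$
a_M(\xi)=\int e\Big(\sum_{\gamma\in\Gamma}\xi_\gamma n^\gamma\Big)\,d\nu_M(n).
$$
We first reduce the theorem to a statement about these symbols:

\begin{proposition}\label{P:reduction}
Theorem~\ref{T:main} holds provided that, for every $\rho\in(1,2]$,

(i) $\cN_p(a_M\colon M\in\D^k)<\infty$ for $1<p<\infty$, and

(ii) for every system and every $f\in L^2$, the functions $a_M(T)f$ converge a.e. as $\uM\to\infty$ with $M\in\D^k$.
\end{proposition}
\begin{proof}
Composing $f$ with a fixed transformation, we can assume that $P_j(0)=0$. Write $P_j(n)=\sum_\gamma p_{j,\gamma}n^\gamma$ and $T_\gamma=\prod_jT_j^{p_{j,\gamma}}$. Then $a_M(T)f$ is the average \eqref{E:av} taken with respect to $\nu_M$.

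The uniform measure on $\bS_i\cap[1,N]$ has nonincreasing density with respect to $\nu_{i,N}$, so it is a convex combination of measures $\nu_{i,N'}$ with $N'\geq2$. Each of these is at most a constant times $\nu_{i,N''}$ for some $N''\in\D$. Hence $\sup_M|A_Mf|\ll\sup_{M\in\D^k}a_M(T)|f|$, and the maximal inequality follows.

It is now enough to prove a.e. convergence for $f\in L^2\cap L^\infty$. Let $N'$ be the least element of $\D$ with $N'\geq N$. By the prime number theorem, the total variation distance between $\nu_{i,N'}$ and the uniform measure on $\bS_i\cap[1,N]$ is at most $2(\rho-1)+o(1)$. So by (ii), for a.e. $x$ any two limit points of $A_Mf(x)$ differ by at most $4k(\rho-1)\norm{f}_\infty$. We let $\rho\to1$ along a sequence. Convergence in norm follows by dominated convergence.
\end{proof}

Next we list the results that we quote. Let $\Sigma_Q\subset\T$ be the set of fractions with denominator at most $Q$, and let $\kappa_{i,q}$ be the uniform probability measure on $\Z/q\Z$ if $\bS_i=\N$, and on its units otherwise. For $r\in(\mathbb{Q}/\Z)^\Gamma$ with least common denominator $q$, and for $y\in\R^\Gamma$, we set
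$$
G(r)=\int e\Big(\sum_\gamma r_\gamma n^\gamma\Big)\prod_i d\kappa_{i,q}(n_i),\qquad
\Phi(y)=\int_{[0,1]^k}e\Big(\sum_\gamma y_\gamma t^\gamma\Big)\,dt.
$$
Below, $R(n)=\sum_{j=0}^d\theta_jn^j$ is a real polynomial in one variable, $J\subset[0,N]$ is an interval, and $\norm{t}$ is the distance from $t$ to $\Z$.

{\bf (F1)} (Siegel-Walfisz.) For every $\beta>0$, if $q\leq(\log N)^\beta$ then
$$
\nu_{i,N}(J\cap(a+q\Z))=\kappa_{i,q}(a)|J|/N+O((\log N)^{-\beta}).
$$

{\bf (F2)} (Weyl and Vinogradov; see \cite[Proposition~4.3]{GT} for the integers and \cite{MS}, \cite{T} for the primes.) For every $\beta>0$ there is $\alpha>0$ with the following property. If $N$ is large and $|\int_Je(R)\,d\nu_{i,N}|\geq(\log N)^{-\beta}$, then for $1\leq j\leq d$ the number $\theta_j$ lies within $(\log N)^\alpha N^{-j}$ of $\Sigma_{(\log N)^\alpha}$.

{\bf (F3)} (\cite[Lemma~4.5]{GT}.) There is $C=C(d)$ with the following property. Let $0<4\eta\leq\delta<1/2$ and $N\geq\delta^{-C}$. If $\norm{R(n)}\leq\eta$ for at least $\delta N$ integers $n\in[1,N]$, then for some positive integer $q\leq\delta^{-C}$ we have $\norm{q\theta_j}\leq\delta^{-C}\eta N^{-j}$ for $0\leq j\leq d$. (The case $j=0$ follows from the others by evaluating $qR$ at one such $n$.)

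{\bf (F4)} (\cite{SW1}, \cite{SW2}.) There is $c=c(k,d)>0$ such that $|G(r)|\ll q^{-c}$ and $|\Phi(y)|\ll(1+|y|)^{-c}$.\footnote{The first bound is usually stated for complete sums, and we can take $c\leq1/d$ there. For sums over units, write $1_{(n_i,q)=1}=\sum_{v_i|q}\mu(v_i)1_{v_i|n_i}$ for each prime variable, with $\mu$ the M\"obius function, and let $v=\prod v_i$. This gives $q^{o(1)}$ complete sums, each with weight $q^{o(1)}/v$ and denominator at least $q/v^d$. So $|G(r)|\ll q^{-c+o(1)}$.}

{\bf (F5)} (The Ionescu-Wainger theorem~\cite{IW}, in the form given in \cite[Section~3]{KMPWW}; see also \cite{KMSZ}.) For every even $p_0\geq2$ there is $C_0$ with the following property. Let $Q$ be large, and let $\psi$ be a Fourier multiplier of norm $K$ on $L^{p_0}(\R)$ that is supported in $[-Q^{-C_0},Q^{-C_0}]$. Then for $p_0'\leq p\leq p_0$ and $\e>0$, the function $\sum_{r\in\Sigma_Q}\psi(t-r)$ is a multiplier of norm $O_{p_0,\e}(Q^\e K)$ on $\ell^p(\Z)$.

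For $p_0=2$, (F5) is Plancherel's theorem. This is the only case needed for $f\in L^2$, and hence for the conjecture of \cite{BMSW}.

Let $\Gamma_1\subset\Gamma$. We call a smooth function on $\R^{\Gamma_1}$ a \emph{$K$-bump} if it is supported in $[-2,2]^{\Gamma_1}$ and its partial derivatives of order at most $2$ in each variable are bounded by $K$. Differences $\xi_\gamma-r_\gamma$ are always taken in $[-1/2,1/2)$.

\begin{lemma}\label{L:bump}
Let $\cB$ be a countable family of symbols of the form $\Psi\big((L_\gamma(\xi_\gamma-r_\gamma))_{\gamma\in\Gamma_1}\big)$, where $\Psi$ is a $K$-bump and $L_\gamma\geq10$. The data $\Psi,L_\gamma,r_\gamma$ may vary over the family. Then $\cN_p(\cB)\ll K$ for $1<p<\infty$.
\end{lemma}
\begin{proof}
The Fourier coefficients of such a symbol, as a function on $\T^{\Gamma_1}$, are
$$
O\Big(K\prod_{\gamma\in\Gamma_1}L_\gamma^{-1}(1+|h_\gamma|/L_\gamma)^{-2}\Big).
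$$
So $|b(T)f|$ is at most $O(K)$ times the result of applying to $|f|$, one after another, the two-sided ergodic maximal operators of the $T_\gamma$.
\end{proof}

We fix a smooth function $\phi$ with $1_{[-1,1]}\leq\phi\leq1_{[-2,2]}$. For $Q\in\N$, $L\geq10Q^2$, and $s\in\R$, we define on $\T$
$$
\pi^s_{Q,L}(t)=\sum_{r\in\Sigma_Q}e(sL(t-r))\,\phi(L(t-r)),\qquad \pi_{Q,L}=\pi^0_{Q,L}.
$$
The next lemma allows us to attach these cutoffs, at all scales at once, to any family of symbols.

\begin{lemma}\label{L:key}
Let $1<p<\infty$. There is $C_1=C_1(p)$ such that the following holds. Let $Q$ be large, $|s|\leq Q$, $\gamma\in\Gamma$, and $L_j=L_0\rho^j$ with $L_0\geq Q^{C_1}$. Then for every countable family $\cB$ of symbols and every $\e>0$,
$$
\cN_p\big(b\cdot\pi^s_{Q,L_j}(\xi_\gamma)\colon b\in\cB,\ j\geq0\big)\ll Q^\e\,\cN_p(\cB).
$$
\end{lemma}
\begin{proof}
Call a sequence of symbols $(w_j)$ \emph{unconditional} if $\norm{w(T)}_{p\to p}\ll Q^\e$ in every system, for every finite sum $w=\sum\pm w_j$. For such a sequence,
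\begin{equation}\label{E:uncond}
\cN_p(bw_j\colon b\in\cB,\ j\geq0)\ll Q^\e\,\cN_p(\cB).
\end{equation}
Indeed, we can assume that there are finitely many $j$. If $w=\sum\epsilon_jw_j$ with independent random signs, then $w_j=\E(\epsilon_jw)$. Hence $\sup_{b,j}|(bw_j)(T)f|\leq\E\sup_b|b(T)w(T)f|$, which gives \eqref{E:uncond}.

Write $\pi_j^s=\pi^s_{Q,L_j}(\xi_\gamma)$ and $\pi_j=\pi_j^0$. We claim that the sequences $(\pi_j^s-\pi_j)$ and $(\pi_j-\pi_{j+1})$ are unconditional. Let $\psi(z)$ be $(e(sz)-1)\phi(z)$ or $\phi(z)-\phi(\rho z)$. Then $|\psi(z)|\ll\min(1,Q|z|)1_{|z|\leq2}$, so $\sum_j|\psi(L_jt)|\ll\log Q$. The kernel $K_j$ of $\psi(L_jt)$ satisfies
$$
\int_{|x|\geq2|y|}|K_j(x-y)-K_j(x)|\,dx\ll\min(|y|/L_j,\ 1,\ QL_j/|y|),
$$
and the sum of these bounds over $j$ is $O(\log Q)$. By the Calder\'on-Zygmund theorem, $\sum\pm\psi(L_jt)$ is a multiplier of norm $O_{p_0}(\log Q)$ on $L^{p_0}(\R)$ for every $1<p_0<\infty$. The claim follows from (F5) and Calder\'on's transference principle~\cite{C}. In the same way, each $\pi_j(T)$ has norm $O(Q^\e)$.

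By \eqref{E:uncond} we can therefore assume that $s=0$. Let $W=Q!$. Choose $j_0,h\geq0$ with $2^h\ll Q\log Q$, such that $L_{j_0}\geq10W$ and $L_j\geq2L_{j_0}$ for $j\geq2^h$.

If $j<2^h$, then $[0,j)$ is a disjoint union of dyadic intervals of distinct lengths. So $\pi_0-\pi_j$ is a sum of terms $\pi_{i2^l}-\pi_{(i+1)2^l}$, with at most one term for each $l<h$. For fixed $l$ these terms form an unconditional sequence in $i$. By \eqref{E:uncond}, the indices $j<2^h$ contribute $O((h+1)Q^\e\cN_p(\cB))$.

If $j\geq2^h$, then
$$
\pi_j=\omega_j\pi_{j_0},\qquad\text{where }\ \omega_j=\sum_{a\bmod W}\phi(L_j(\xi_\gamma-a/W)).
$$
The Fourier coefficients of $\omega_j$ are supported on $W\Z$ and are $O(WL_j^{-1}(1+|n|/L_j)^{-2})$. Hence $|(b\pi_j)(T)f|$ is at most a constant times the two-sided ergodic maximal function, for $T_\gamma^W$, of $\sup_{b\in\cB}|b(T)\pi_{j_0}(T)f|$. So these indices contribute $O(Q^\e\cN_p(\cB))$. As $h\ll\log Q$ and $\e$ is arbitrary, the lemma follows.
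\end{proof}

The major arcs of the box $M$ are selected by the symbol
$$
\Pi_{Q,M}(\xi)=\prod_{\gamma\in\Gamma}\pi_{Q,M^\gamma/Q}(\xi_\gamma).
$$
It equals $1$ if every $\xi_\gamma$ is within $Q/M^\gamma$ of $\Sigma_Q$, and it vanishes if some $\xi_\gamma$ is farther than $2Q/M^\gamma$ from $\Sigma_Q$. From now on $M\in\D^k$, and $Q$ is at most a fixed power of $\log\uM$. So for large $Q$ we can apply Lemma~\ref{L:key} once for each coordinate. Thus, multiplying a family by the symbols $\Pi_{Q,M}$ or $1-\Pi_{Q,M}$ increases $\cN_p$ by a factor of at most $O(Q^\e)$. The same is true if only some of the coordinates are used.

\begin{proposition}\label{P:major}
Let $1<p<\infty$. There is $c=c(p,k,d)>0$ such that for all $\alpha,\e>0$ and all large $Q$,
\begin{gather}
\cN_p\big(a_M\Pi_{Q,M}\colon (\log\uM)^\alpha\geq Q\big)\ll Q^\e,\label{E:major1}\\
\cN_p\big(a_M(\Pi_{2Q,M}-\Pi_{Q,M})\colon (\log\uM)^\alpha\geq 2Q\big)\ll Q^{-c}.\label{E:major2}
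\end{gather}
\end{proposition}
\begin{proof}
Let $D=4|\Gamma|+1$. Given $r\in\Sigma_Q^\Gamma$, we use the variables $y_\gamma=M^\gamma(\xi_\gamma-r_\gamma)$. Sums over $r$ are understood with this convention.

{\bf First step.} We claim that if $M\in[2,\infty)^k$, $(\log\uM)^{2\alpha}\geq Q$, and $|y_\gamma|\leq2Q$ for all $\gamma$, then
\begin{equation}\label{E:approx}
a_M(\xi)=G(r)\Phi(y)+O(Q^{-D}),
\end{equation}
and that this estimate can be differentiated up to twice in each $y_\gamma$.

The left side, or one of these derivatives of it, has the form
$$
\int e\Big(\sum_\gamma r_\gamma n^\gamma\Big)\,g(n_1/M_1,\ldots,n_k/M_k)\,d\nu_M(n),
$$
where $g$ is $O(1)$ on $[0,1]^k$ and has Lipschitz constant $O(Q)$. Let $q\leq Q^{|\Gamma|}$ be the denominator of $r$. Cut each side of the box into $H=Q^{D+1}$ equal intervals, and then into residue classes modulo $q$. On each resulting block the first factor is constant and the second varies by $O(Q^{-D})$. By (F1), the measure of each block is the expected one up to an arbitrarily large negative power of $Q$. Summing over the $(qH)^k$ blocks gives $G(r)\int g+O(Q^{-D})$, as claimed.

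After multiplication by $\prod_\gamma\phi(y_\gamma/Q)$, the error in \eqref{E:approx} is an $O(Q^{2|\Gamma|-D})$-bump in the variables $y_\gamma/Q$. There are at most $Q^{2|\Gamma|}$ points $r$. So Lemma~\ref{L:bump} gives
\begin{equation}\label{E:model}
a_M\Pi_{Q,M}=\sum_{r\in\Sigma_Q^\Gamma}G(r)\Phi(y)\prod_\gamma\phi(y_\gamma/Q)+w_M,
\end{equation}
where $\cN_p(w_M\colon(\log\uM)^\alpha\geq Q)\ll Q^{-1}$.

{\bf Second step.} We prove \eqref{E:major1}. Let $M_0$ be the short box all of whose sides equal $\exp(Q^{1/(2\alpha)})$. If $(\log\uM)^\alpha\geq Q$, then $M_0^\gamma/M^\gamma\ll Q^{-D-1}$. Applying \eqref{E:approx} to $M_0$, we find that $a_{M_0}(\xi)=G(r)+O(Q^{-D})$ when $|y_\gamma|\leq2Q$ for all $\gamma$, again with derivatives in $y$. By Lemma~\ref{L:bump} we can therefore replace $G(r)$ by $a_{M_0}(\xi)$ in \eqref{E:model}, with another error of the same size. The main term then becomes
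$$
\int_{[0,1]^k}a_{M_0}(\xi)\prod_{\gamma\in\Gamma}\pi^{Qt^\gamma}_{Q,M^\gamma/Q}(\xi_\gamma)\,dt.
$$
Now $a_{M_0}(T)$ is a single contraction of $L^p$. For each fixed $t$ we apply Lemma~\ref{L:key} once for each $\gamma$, and we obtain \eqref{E:major1}.

{\bf Third step.} We prove \eqref{E:major2}. By \eqref{E:major1} and interpolation, it suffices to treat $p=2$. By \eqref{E:model} we can replace our symbol by the sum over $r\in\Sigma_{2Q}^\Gamma$ of
$$
\Psi_r(y)=G(r)\Phi(y)\Big(\prod_\gamma\phi(y_\gamma/2Q)-1_{\Sigma_Q^\Gamma}(r)\prod_\gamma\phi(y_\gamma/Q)\Big).
$$
This function vanishes unless $r$ has denominator greater than $Q$ or $|y|>Q$. So by (F4) we have $|\Psi_r|\ll Q^{-c}$. Its derivatives of any fixed order are $O(1)$.

Let $\chi(t)=\phi(Q^Dt)$. For $E\subset\Gamma$, let $y^E$ be obtained from $y$ by setting the coordinates outside $E$ equal to $0$, and let
$$
\chi_E(y)=\prod_{\gamma\in E}(1-\chi(y_\gamma))\prod_{\gamma\notin E}\chi(y_\gamma).
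$$
Since $\sum_E\chi_E=1$, we can fix $E$ and estimate $\sum_r\Psi_r(y)\chi_E(y)$.

The function $(\Psi_r(y)-\Psi_r(y^E))\chi_E(y)$ is a signed sum of terms
$$
(\Psi_r(y)-\Psi_r(y^E))\prod_{\gamma\in F}\chi(y_\gamma),\qquad \Gamma\setminus E\subset F\subset\Gamma.
$$
On the support of such a term, $y-y^E=O(Q^{-D})$. Hence the term is an $O(Q^{2|\Gamma|-D})$-bump in the variables $Q^Dy_\gamma$ for $\gamma\in F$ and $y_\gamma/2Q$ for $\gamma\notin F$. By Lemma~\ref{L:bump} these terms contribute $O(Q^{-1})$ in total.

We are left with
$$
\sum_r\Psi_r(y^E)\chi_E(y)=b_\Lambda(\xi)\prod_{\gamma\notin E}\pi_{2Q,Q^DM^\gamma}(\xi_\gamma),
$$
where the symbol
$$
b_\Lambda(\xi)=\sum_r\Psi_r(y^E)\prod_{\gamma\in E}(1-\chi(y_\gamma))\prod_{\gamma\notin E}\phi(20Q^2(\xi_\gamma-r_\gamma))
$$
depends on $M$ only through $\Lambda=(M^\gamma)_{\gamma\in E}\in\D^E$. For a given $\xi$, only the nearest $r$ can contribute, and only if $Q^{-D}\leq M^\gamma|\xi_\gamma-r_\gamma|\leq4Q$ for all $\gamma\in E$. So $b_\Lambda(\xi)\neq0$ for only $O((\log Q)^{|E|})$ values of $\Lambda$. By \eqref{E:square}, the family $(b_\Lambda)$ has $\cN_2\ll Q^{-c}(\log Q)^{|\Gamma|}$. The remaining factors cost $O(Q^\e)$ by Lemma~\ref{L:key}. This proves \eqref{E:major2}, with a smaller $c$.
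\end{proof}

We now come to the induction. Given $\alpha$, we denote by $Q_N$ the largest power of $2$ not exceeding $(\log N)^\alpha$.

\begin{proposition}\label{P:key}
Let $1<p<\infty$.

(i) We have $\cN_p(a_M\colon M\in\D^k)<\infty$.

(ii) For every $\beta>0$ there is $\alpha_0$ such that, for every $\alpha\geq\alpha_0$ and all large $N\in\D$,
\begin{equation}\label{E:key}
\cN_p\big(a_M(1-\Pi_{Q_N,M})\colon\uM\geq N\big)\ll(\log N)^{-\beta}.
\end{equation}
\end{proposition}
\begin{proof}
We use induction on $k$, for all $p$ and all choices of the sets $\bS_i$ simultaneously. When $k=0$ we have $a_M=\Pi_{Q,M}=1$ and there is nothing to prove. So let $k\geq1$. The main task is to show that for every $\beta$, if $\alpha$ is large enough, then
\begin{equation}\label{E:minor}
\cN_2\big(a_M(1-\Pi_{Q_N,M})\colon\uM=N\big)\ll(\log N)^{-\beta}.
\end{equation}
After relabelling the variables, we can assume that $M=(N,M')$, where all coordinates of $M'$ are at least $N$. In the first three steps $N$ is fixed and large, the families are indexed by $M'$, and $Q=Q_N$.

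{\bf First step.} We freeze the first variable. Objects in the other $k-1$ variables are marked with a prime. Write $\gamma=(j,\gamma')$. Let $\Gamma_0$ consist of the indices with $\gamma'=0$, and let $\Gamma_1=\Gamma\setminus\Gamma_0$. For $n\in\N$ set
$$
u_n(\xi)=e\Big(\sum_{j=1}^d\xi_{j,0}n^j\Big),\qquad
\lambda_n(\xi)=\Big(\sum_{j=0}^d\xi_{j,\gamma'}n^j\Big)_{\gamma'\in\Gamma'}.
$$
Then $u_n$ is a character, $\lambda_n$ is a homomorphism, and
\begin{equation}\label{E:freeze}
a_M=\int u_n\cdot(a'_{M'}\circ\lambda_n)\,d\nu_{1,N}(n).
\end{equation}
By the induction hypothesis (i), it follows that
\begin{equation}\label{E:fixedN}
\cN_p(a_M\colon M_1=N)\ll1,\qquad 1<p<\infty.
\end{equation}
This bound is valid for every $N\in\D$, with $M'$ unrestricted. By the induction hypothesis (ii), we can choose an integer $Q_0$, comparable to a fixed power of $\log N$, such that $Q_0\geq(\log N)^{2\beta+2}$ and
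\begin{equation}\label{E:hyp}
\cN_2\big(a'_{M'}(1-\Pi'_{Q_0,M'})\big)\ll(\log N)^{-\beta-1}.
\end{equation}
Let $Q_1=Q_0^{C_2}$, where $C_2=C_2(d)$ is a large integer. Neither $Q_0$ nor $Q_1$ depends on $\alpha$, and we take $\alpha$ so large that $Q\geq2Q_1$.

Let $\Pi^0_{Q,M}$ and $\Pi^1_{Q,M}$ be the products of the factors of $\Pi_{Q,M}$ with $\gamma\in\Gamma_0$ and $\gamma\in\Gamma_1$, respectively. The first does not depend on $M'$. Since $\Pi^1_{Q,M}=1$ on the support of $\Pi^1_{Q_1,M}$, we have
\begin{equation}\label{E:split}
a_M(1-\Pi_{Q,M})=a_M(1-\Pi^1_{Q_1,M})(1-\Pi_{Q,M})+a_M\Pi^1_{Q_1,M}(1-\Pi^0_{Q,M}).
\end{equation}

{\bf Second step.} We estimate the first term in \eqref{E:split}, which is zero if $k=1$. We insert \eqref{E:freeze} and split $a'_{M'}$ into $a'_{M'}(1-\Pi'_{Q_0,M'})$ and $a'_{M'}\Pi'_{Q_0,M'}$. By \eqref{E:hyp} and Lemma~\ref{L:key}, the first part contributes $O(Q^\e(\log N)^{-\beta-1})$. The second part gives $\int u_nb_{n,M'}\,d\nu_{1,N}(n)$, where
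$$
b_{n,M'}=\big((a'_{M'}\Pi'_{Q_0,M'})\circ\lambda_n\big)\cdot(1-\Pi^1_{Q_1,M})(1-\Pi_{Q,M}).
$$
By the induction hypothesis (i) and Lemma~\ref{L:key}, the family $(b_{n,M'})_{M'}$ has $\cN_2\ll Q^\e$, uniformly in $n$.

Let $Z_n$ be the set of $\xi$ such that $b_{n,M'}(\xi)\neq0$ for some $M'$. We claim that
\begin{equation}\label{E:rare}
\nu_{1,N}\{n\colon\xi\in Z_n\}\leq|\Gamma'|/Q_0\qquad\text{for every }\xi\in\T^\Gamma.
\end{equation}
If $\xi\in Z_n$, then for some $\gamma'\in\Gamma'$ the number $\Lambda=(M')^{\gamma'}$, which lies in $\D\cap[N,\infty)$, has the following two properties:

(a) $R(n)=\sum_{j=0}^d\xi_{j,\gamma'}n^j$ lies within $2Q_0/\Lambda$ of $\Sigma_{Q_0}$.

(b) For some $j$, the distance from $\xi_{j,\gamma'}$ to $\Sigma_{Q_1}$ exceeds $Q_1/(N^j\Lambda)$.

Fix $\xi$ and $\gamma'$. Property (b) does not involve $n$. Let $\Lambda_0$ be the least element of $\D\cap[N,\infty)$ that has it; if there is none, then no $n$ arises from this $\gamma'$. Every $n$ that does arise satisfies (a) with $\Lambda_0$ in place of $\Lambda$.

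Suppose that these $n$ have measure greater than $1/Q_0$. Each atom of $\nu_{1,N}$ is $O(\log N/N)$, so there are at least $N/Q_0^2$ of them. Hence, for some $q\leq Q_0$, we have $\norm{qR(n)}\leq2Q_0^2/\Lambda_0$ for at least $N/Q_0^3$ integers $n\leq N$. We apply (F3) to $qR$. If $C_2$ is large enough, we obtain $q'\leq Q_1$ with $\norm{q'\xi_{j,\gamma'}}\leq Q_1/(N^j\Lambda_0)$ for all $j$. This contradicts (b), and \eqref{E:rare} follows.

Now take any system and any $f\in L^2$. Since $b_{n,M'}(T)f=b_{n,M'}(T)1_{Z_n}(T)f$, the Cauchy-Schwarz inequality, Fubini's theorem, and \eqref{E:rare} give
\begin{align*}
\int\Big\|\sup_{M'}|b_{n,M'}(T)f|\Big\|_2\,d\nu_{1,N}(n)
&\ll Q^\e\Big(\int\sigma_f(Z_n)\,d\nu_{1,N}(n)\Big)^{1/2}\\
&\ll Q^\e Q_0^{-1/2}\norm{f}_2.
\end{align*}
Taking $\e=1/\alpha$, we conclude that the first term in \eqref{E:split} has $\cN_2\ll(\log N)^{-\beta}$.

{\bf Third step.} We estimate the second term in \eqref{E:split}. The symbol $\Pi^1_{Q_1,M}$ is a sum over $r\in\Sigma_{Q_1}^{\Gamma_1}$. Fix $r$, with denominator $q\leq Q_1^{|\Gamma|}$, and put $z_\gamma=M^\gamma(\xi_\gamma-r_\gamma)/Q_1$ for $\gamma\in\Gamma_1$. The corresponding part of $a_M\Pi^1_{Q_1,M}$ is
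\begin{equation}\label{E:blocks}
\sum_{a\bmod q}\ \int_{n\equiv a\bmod q}u_n(\xi)\,\Psi_{a,n/N,M'}(z)\,d\nu_{1,N}(n).
\end{equation}
Here, for $s\in[0,1]$, the function $\Psi_{a,s,M'}(z)$ is the product of $\prod_{\gamma\in\Gamma_1}\phi(z_\gamma)$ and
$$
\int e\Big(\sum_{\gamma=(j,\gamma')\in\Gamma_1}\Big(r_\gamma a^j(n')^{\gamma'}+Q_1z_\gamma s^j\frac{(n')^{\gamma'}}{(M')^{\gamma'}}\Big)\Big)\,d\nu'_{M'}(n').
$$
Both $\Psi_{a,s,M'}$ and its derivative in $s$ are $O(Q_1^{2|\Gamma|+1})$-bumps.

Let $H=\lceil Q_1^{5|\Gamma|+1}(\log N)^\beta\rceil$, and cut $(0,N]$ into $H$ equal blocks $J$. For $n\in J$, we replace $n/N$ in \eqref{E:blocks} by its value $s_J$ at the right endpoint of $J$. There are at most $Q_1^{3|\Gamma|}$ pairs $(r,a)$. So Lemma~\ref{L:bump}, applied for each $n$, shows that the total error has $\cN_2\ll Q_1^{5|\Gamma|+1}/H$. The fixed factor $1-\Pi^0_{Q,M}$ does not increase this bound. What remains is the sum over $r,a,J$ of
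$$
S_{a,J}(\xi)(1-\Pi^0_{Q,M}(\xi))\cdot\Psi_{a,s_J,M'}(z),\qquad
S_{a,J}=\int_{J\cap(a+q\Z)}u_n\,d\nu_{1,N}(n).
$$
Only the factor $\Psi_{a,s_J,M'}(z)$ depends on $M'$.

Suppose that $|S_{a,J}(\xi)|\geq H^{-2}$. Expanding the congruence condition in additive characters, we get $|\int_Ju_n(\xi)e(hn/q)\,d\nu_{1,N}(n)|\geq H^{-2}$ for some integer $h$. Both $H$ and $q$ are bounded by powers of $\log N$ that do not depend on $\alpha$. So if $\alpha$ is large enough, (F2) shows that each $\xi_{j,0}$ lies within $Q/N^j$ of $\Sigma_Q$, and then $\Pi^0_{Q,M}(\xi)=1$. Hence
$$
|S_{a,J}(1-\Pi^0_{Q,M})|\leq H^{-2}
$$
everywhere. We apply this fixed symbol first and then use Lemma~\ref{L:bump}. The sum over $r,a,J$ then has $\cN_2\ll Q_1^{5|\Gamma|+1}H\cdot H^{-2}\leq(\log N)^{-\beta}$. This completes the proof of \eqref{E:minor}.

{\bf Fourth step.} We close the induction. By \eqref{E:fixedN} and Lemma~\ref{L:key}, the family in \eqref{E:minor} has $\cN_p\ll\log N$ for every $1<p<\infty$. Since $\beta$ is arbitrary, interpolation shows that \eqref{E:minor} also holds with $\cN_p$ in place of $\cN_2$. We use it with $\beta+1$ in place of $\beta$.

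If $\uM=N'\geq N$, then
$$
1-\Pi_{Q_N,M}=(1-\Pi_{Q_{N'},M})+\sum_{Q_N\leq Q<Q_{N'}}(\Pi_{2Q,M}-\Pi_{Q,M}),
$$
where $Q$ runs over the powers of $2$. By \eqref{E:minor} and \eqref{E:major2}, the left side of \eqref{E:key} is at most a constant times
$$
\sum_{N'\in\D,\ N'\geq N}(\log N')^{-\beta-1}+\sum_{Q\geq Q_N}Q^{-c}.
$$
The exponent $c$ does not depend on $\alpha$. So this is $O((\log N)^{-\beta})$ once $\alpha\geq\beta/c$, which proves (ii).

For (i), take $\beta=1$ and fix an admissible $\alpha$ and a large $N$. The boxes with $\uM\geq N$ are covered by \eqref{E:key} and \eqref{E:major1}. In any other box some side takes one of finitely many values, and \eqref{E:fixedN} applies after relabelling.
\end{proof}

The theorem now follows quickly, because for fixed $Q$ the major arcs shrink to a finite set.

\begin{proof}[Proof of Theorem~\ref{T:main}]
It remains to verify condition (ii) of Proposition~\ref{P:reduction}. By Proposition~\ref{P:key}(i), the functions $f\in L^2$ for which it holds form a closed subspace.

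If $\sigma_f$ is concentrated at one rational point $r$, then $a_M(T)f=a_M(r)f$, and this converges to $G(r)f$ by (F1). So we can assume that $\sigma_f$ gives no mass to $(\mathbb{Q}/\Z)^\Gamma$. We show that the limit is then zero.

Take $\beta=1$ and an admissible $\alpha$ in Proposition~\ref{P:key}(ii). Fix a large $N\in\D$ and let $Q=Q_N$. Let $U$ be an open neighborhood of the finite set $\Sigma_Q^\Gamma$. When $\uM$ is large enough, $\Pi_{Q,M}$ is supported in $U$, and hence
$$
a_M(T)f=\big(a_M(1-\Pi_{Q,M})\big)(T)f+(a_M\Pi_{Q,M})(T)\,1_U(T)f.
$$
By \eqref{E:key} and \eqref{E:major1} we get
$$
\Big\|\limsup_{\uM\to\infty}|a_M(T)f|\Big\|_2\ll\frac{\norm{f}_2}{\log N}+Q\,\sigma_f(U)^{1/2}.
$$
We first shrink $U$ to $\Sigma_Q^\Gamma$, which makes $\sigma_f(U)$ tend to $0$, and then let $N\to\infty$.
\end{proof}

The proof also identifies the limit. If $P_j(0)=0$ for all $j$ and $f\in L^2$, it is
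\begin{equation}\label{E:limit}
\sum_{r\in(\mathbb{Q}/\Z)^\Gamma}G(r)\,1_{\{r\}}(T)f,
\end{equation}
with $T_\gamma$ as in the proof of Proposition~\ref{P:reduction}. In particular, for one totally ergodic transformation of a probability space and one nonconstant polynomial, the limit is $\int f\,d\mu$.

\section{Real polynomials}
We use the standard suspension construction, applying Theorem~\ref{T:main} to finitely many elements of a flow.

\begin{proof}[Proof of Theorem~\ref{T:real}]
For $h\in\Z^\ell$ write $T^h=\prod_jT_j^{h_j}$. Integer parts $[\cdot]$ and fractional parts $\{\cdot\}$ of vectors are taken coordinatewise. The formula
$$
S^t(x,u)=(T^{[u+t]}x,\{u+t\}),\qquad t\in\R^\ell,
$$
defines a measure preserving action of $\R^\ell$ on $X\times[0,1)^\ell$. Write $P=(P_1,\ldots,P_\ell)$ as $P(n)=v_0+\sum_\gamma v_\gamma n^\gamma$. Then $S^{P(n)}=S^{v_0}\prod_\gamma(S^{v_\gamma})^{n^\gamma}$. We apply Theorem~\ref{T:main} to the transformations $S^{v_\gamma}$, the monomials $n^\gamma$, and the function $(x,u)\mapsto f(x)$. It shows that the averages
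$$
A^u_Mf(x)=\E_{n\in\prod_i(\bS_i\cap[1,M_i])}\ f(T^{[u+P(n)]}x)
$$
satisfy the maximal inequality on $X\times[0,1)^\ell$ and converge for a.e. $(x,u)$. We have to pass to $u=0$.

Since $[u+P(n)]-[P(n)]\in\{0,1\}^\ell$, for every $u$ we have $|A^0_Mf|\leq A^u_Mg$, where $g=\sum_{h\in\{0,1\}^\ell}|f|\circ T^{-h}$. Integrating in $u$ gives the maximal inequality for $A_M^0$. So it suffices to prove a.e. convergence for bounded $f\in L^p(\mu)$.

The vectors $[u+P(n)]$ and $[P(n)]$ agree unless $\{P_j(n)\}\geq1-u_j$ for some $j$. If $P_j-P_j(0)$ has rational coefficients, then $\{P_j(n)\}$ takes finitely many values, so this inequality never holds when $u_j$ is small. Otherwise, we apply \eqref{E:limit} to the rotations of $\T$ by the coefficients of $P_j$ and to the nontrivial characters of $\T$. This shows that $P_j(n)$ is equidistributed modulo $1$ as $\uM\to\infty$, so the proportion of $n$ that satisfy the inequality tends to $u_j$. Hence, for all small $u$ and a.e. $x$,
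$$
\limsup_{\uM\to\infty}|A^u_Mf(x)-A^0_Mf(x)|\leq2(u_1+\cdots+u_\ell)\norm{f}_\infty.
$$
By Fubini's theorem there is a sequence of points $u$ tending to $0$, for each of which $A^u_Mf$ converges a.e. It follows that $A^0_Mf$ converges a.e.
\end{proof}

\end{document}
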